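\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IT}{\mathbb{T}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Db}{\mathcal{D}^b}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\LL}{\mathsf{L}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\cone}{cone}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Exceptional sequences on Hirzebruch surfaces]
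{Exceptional Sequences on Hirzebruch Surfaces and on Rational Surfaces with a Semifree $\IC^*$-Action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that mutations and shifts act transitively on the full exceptional sequences of every smooth complex projective rational surface with a semifree $\IC^*$-action. In particular, the Bondal--Polishchuk conjecture holds for all Hirzebruch surfaces. We encode exceptional sequences by diagrams of arcs in $\IC^*$, and we classify these diagrams using pseudoholomorphic spheres.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\noindent
Bondal and Polishchuk conjectured that any two full exceptional sequences in a triangulated category are related by mutations and shifts \cite[Conj.~2.2]{BoP}. We prove this for a class of rational surfaces with unbounded Picard rank and with curves of arbitrarily negative self-intersection. A non-trivial $\IC^*$-action is \emph{semifree} if every stabiliser is trivial or all of $\IC^*$.

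\begin{theorem*}
Let $X$ be a smooth complex projective rational surface with a semifree $\IC^*$-action. Then any two full exceptional sequences in $\Db(X)$ are related by mutations and shifts. This applies to
\begin{itemize}
\item every Hirzebruch surface $\IF_n$;
\item the blow-up of $\IF_n$ in any number of points on two disjoint sections;
\item the blow-up of $\IP^2$ in any number of points on a line.
\end{itemize}
The points may be infinitely near along these curves.
\end{theorem*}

This is Theorem~\ref{thm:main}. Our starting point is the work of Hille and Ploog \cite{HP} on the Auslander algebra $\cA_t$ of $\IC[x]/(x^t)$, whose derived category is generated by line bundles attached to a chain of $(-2)$-curves. They obtain every full exceptional sequence of $\cA_t$-modules from a standard one, by spherical twists and also by mutations. Our surfaces contain such chains of any length, together with up to two curves of arbitrary self-intersection. Curves of self-intersection at most $-3$ are the main difficulty. For instance, $\IF_n$ with $n\geq3$ has only standard autoequivalences, but its exceptional objects need not be shifts of sheaves; see Example~\ref{ex:complexes}. So one cannot reduce to sheaves by twisting.

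The proof has three steps. First, an exceptional object restricts to a spherical object on an anticanonical cycle, and so gives a loop on a punctured torus. Two components of the cycle move in a pencil. Exchanging them shows that the loop is invariant under an elliptic involution. This turns a full exceptional sequence into an \emph{arc diagram} in $\IC^*$; see Section~\ref{sec:spherical}. Second, an arc diagram is the braid monodromy of a real surface in $\IP^1\times\IP^1$. We move this surface so that it becomes a double cover of the \emph{other} factor, where it is easy to classify; see Theorem~\ref{thm:arcs}. Third, the arc diagram determines the sequence up to an autoequivalence, which we express by mutations.

We mention related results. Transitivity was proved for del Pezzo surfaces by Kuleshov and Orlov \cite{KO}, for $\IF_2$ by Ishii, Okawa and Uehara \cite{IOU}, and for Fano threefolds with a full exceptional sequence of length four by Nordskova and Van den Bergh \cite{NV}. A numerical version for surfaces is due to Krah \cite{Kr}. The conjecture fails for certain graded gentle algebras \cite{CHS} and for a weak Fano threefold \cite{No}. As far as we know, it was open for $\IF_n$ for every $n\geq3$. We do not address whether every exceptional sequence extends to a full one.

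Restriction to an anticanonical divisor is also the method of \cite{NV}, and the relation to Dehn twists on a punctured torus is part of mirror symmetry \cite{HK}. We use it in the form established by Opper \cite{Op}. Braiding a symplectic surface by pseudoholomorphic lines is a known technique based on \cite{Gr}; see \cite{BoO,KK,SiT}, and \cite{Iso} for surfaces with a fixed end. Uniqueness statements like Theorem~\ref{thm:arcs} fail for general braids on four strands \cite{BV}.

\subsubsection*{Conventions}
We work over $\IC$, and all functors are derived. We write $\Hom^\bullet(A,B)=\bigoplus_l\Hom(A,B[l])[-l]$. Left mutations and spherical twists \cite{SeT} are
\[ \LL_EA=\cone(\Hom^\bullet(E,A)\otimes E\to A), \qquad
   \TT_SA=\cone(\Hom^\bullet(S,A)\otimes S\to A). \]
We write $\cE\sim\cE'$ if two exceptional sequences are related by mutations and shifts. Serre duality gives the \emph{rotation} of a full sequence,
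\[ (E_1,\ldots,E_N)\sim(E_2,\ldots,E_N,E_1\otimes\omega_X^{-1}). \]
Two exceptional sequences with the same terms are equivalent, since they differ by transpositions of adjacent, completely orthogonal objects.

\section{The surfaces and their standard sequences}

\subsection{Ruled type and plane type}
Consider one of the following configurations.
\begin{itemize}
\item \emph{Ruled type.} $X_0$ is a Hirzebruch surface with disjoint sections $C_+$ and $C_-$. The \emph{pencil} is the ruling, and $F$ is the class of a fibre.
\item \emph{Plane type.} $X_0=\IP^2$ and $C_-$ is a line. The \emph{pencil} consists of the lines through a fixed point off $C_-$, and $F$ is the class of a line. We put $C_+=0$.
\end{itemize}
Let $X$ be obtained from $X_0$ by $k\geq0$ successive blow-ups in points of the strict transform of $C_-$. We keep the names $C_\pm$ for the strict transforms and $F$ for the pullback. Let $e_1,\ldots,e_k$ be the total transforms of the exceptional curves. The $e_j$ over one point of $X_0$ form a \emph{cluster}, and we number each cluster consecutively. We put $q=-C_-^2$ and
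\[ (m,p)=(4,-C_+^2) \text{ in ruled type}, \qquad (m,p)=(3,1) \text{ in plane type}. \]
Then $k=p+q$.

\begin{lemma}\label{lem:types}
A smooth projective rational surface has a semifree $\IC^*$-action if and only if it is of ruled or plane type.
\end{lemma}

\begin{proof}
The action on $X_0$ along the pencil which fixes $C_\pm$ is semifree, and it stays semifree after blowing up points of fixed curves.

Conversely, take a semifree action. An isolated source or sink has weights $\pm(1,1)$. Blowing it up keeps the action semifree and gives a fixed $(-1)$-curve. Once source and sink are curves $C_\pm$, the surface is an iterated equivariant blow-up of a Hirzebruch surface with fixed sections $C_\pm$, by \cite{OW}. Blowing up a fixed point of weights $(1,-1)$ would create stabilisers of order two, so all centres lie on $C_\pm$. Hence the singular fibres are chains from $C_+$ to $C_-$ with self-intersections $-1,-2,\ldots,-2,-1$. Contracting them from the end at $C_-$ shows that the surface is of ruled type.

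If we blew up one point at the start, we name its exceptional curve $C_+$, and the original surface is of plane type. If we blew up two, then $p=q=1$. So the original surface has Picard rank two and is a Hirzebruch surface.
\end{proof}

The first paragraph of the proof covers all surfaces listed in the introduction. From now on, $X$ is of ruled or plane type.

\begin{lemma}\label{lem:surface}
The class $F$ is nef, and the following hold.
\begin{enumerate}
\item $-K_X=C_++C_-+2F$, and this class is big.
\item The $(-2)$-curves on $X$ are the differences $e_j-e_{j+1}$ within a cluster, and possibly $C_+$ and $C_-$. They form disjoint chains.
\item The classes orthogonal to $F$, $C_+$ and $C_-$ are the $\sum x_je_j$ with $\sum x_j=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The formula holds on $X_0$ and survives each blow-up. Moreover, $C_++lF$ is the pullback of an ample class for $l\gg0$.

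(2) By (1), a $(-2)$-curve other than $C_\pm$ is orthogonal to $F$ and $C_\pm$. So it is contracted in $X_0$ and disjoint from $C_\pm$.

(3) The classes $F$ and $C_+$ generate $\Pic(X_0)$, and $e_j\cdot C_-=1$.
\end{proof}

\subsection{The standard sequence}
The \emph{standard sequence} on $X$ is
\[ \cL=\big(\cO,\ \cO(e_k),\ldots,\cO(e_1),\ \cO(F),\ \cO(F+C_+),\ \cO(2F+C_+)\big), \]
where $\cO(F+C_+)$ is omitted in plane type. Its length is $N=k+m$.

\begin{proposition}\label{prop:standard}
The sequence $\cL$ is full and exceptional, and $\cL\otimes M\sim\cL$ for every line bundle $M$.
\end{proposition}

\begin{proof}
We use induction on $k$ and the decompositions of \cite{Or}. For $k=0$, this is the sequence of Beilinson or Orlov. On $\IP^2$, one rotation gives $\cL(F)$. On a Hirzebruch surface, a pair $(M,M(F))$ mutates to $(M(F),M(2F))$, so $\cL\sim\cL(F)$. Two rotations, followed by mutations of the last pair, give $\cL(F+C_+)$.

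For $k>0$, let $\pi\colon X\to X'$ contract $e=e_k$. Let $\cL'$ be the standard sequence on $X'$, and put $G=\cO_e(e)$. Then $(G,\pi^*\cL')$ is a full exceptional sequence. For $M\in\pi^*\Pic(X')$ we have $\Hom^\bullet(G,M)=\IC[-1]$, with non-split extension
\[ 0\to M\to M(e)\to G\to0. \]
So mutating the pair $(G,\cO)$ gives $(G,\pi^*\cL')\sim\cL$. As $G\otimes M\cong G$, induction yields $\cL\otimes M\sim\cL$ for these $M$. Finally, mutate all terms to the left of $G$ and rotate back:
\[ (G,\pi^*\cL')\sim(\pi^*\cL'(e),G)\sim(G\otimes\omega_X,\pi^*\cL'(e))
   =(G,\pi^*\cL')\otimes\cO(e). \qedhere \]
\end{proof}

The order of the clusters was arbitrary. Hence $\cO(e_j)$ and $\cO(e_l)$ are completely orthogonal if they belong to different clusters.

\begin{example}\label{ex:complexes}
A cluster of length $t$ gives the subsequence $(\cO(e_t),\ldots,\cO(e_1))$. It generates $\Db(\cA_t)$, by \cite[App.~B]{HP}.

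Now let $C$ be the negative section of $\IF_n$, with $n\geq2$. Up to a line bundle, the pair $(\cO(-C),\cO)$ occurs in $\cL$, and its Hom complex is $\IC\oplus\IC^{n-1}[-1]$. Thus $E=\LL_{\cO(-C)}\cO$ is an extension $0\to\cO_C\to E\to\cO(-C)^{n-1}\to0$. The next mutation is the cone of a map $E^{n-1}\oplus E[-1]\to\cO(-C)$, and it has two non-zero cohomology sheaves.
\end{example}

\section{Exceptional and spherical objects}\label{sec:spherical}

\subsection{Restriction to an anticanonical cycle}
Let $D$ be an abstract cycle of $m$ projective lines. In cyclic order, we call its components $D_-,D_1,D_+,D_2$ in ruled type and $D_-,D_1,D_2$ in plane type. Statements involving $D_+$ are to be omitted in plane type.

Let $\cM$ be the variety of embeddings $i\colon D\to X$ which send $D_\pm$ to $C_\pm$, and send $D_1,D_2$ to two distinct members of the pencil avoiding the centres of the blow-ups. It is a $(\IC^*)^m$-torsor over an open subset of $\IP^1\times\IP^1$, so it is irreducible. For $i\in\cM$, the image $i(D)$ is anticanonical. The degrees of $i^*\omega_X$ on $D_+,D_-,D_1,D_2$ are
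\begin{equation}\label{eq:degrees}
 p-2,\qquad q-2,\qquad m-6,\qquad m-6.
\end{equation}

\begin{lemma}\label{lem:restriction}
Let $(E_1,\ldots,E_N)$ be a full exceptional sequence, let $i\in\cM$, and put $S_j=i^*E_j$.
\begin{enumerate}
\item Each $S_j$ is spherical, and $\Hom^\bullet(E_l,E_j)\to\Hom^\bullet(S_l,S_j)$ is bijective for $l<j$. In particular, $i^*\LL_{E_l}E_j\cong\TT_{S_l}S_j$.
\item $\TT_{S_1}\cdots\TT_{S_N}Y\cong Y\otimes i^*\omega_X[2]$ for all $Y\in\Db(D)$.
\end{enumerate}
\end{lemma}

Both statements are well known; compare \cite{AA}.

\begin{proof}
(1) The dualising sheaf of $D$ is trivial, and Serre duality on $X$ gives a triangle
\[ \Hom^\bullet(E_j,E_l)^*[-2]\to\Hom^\bullet(E_l,E_j)\to\Hom^\bullet(S_l,S_j). \]

(2) Put $Y_j=\TT_{S_{j+1}}\cdots\TT_{S_N}Y$. By descending induction, we construct objects $G_j\in\langle E_1,\ldots,E_j\rangle$ and maps $f_j\colon i^*G_j\to Y_j$ with cone $Y\otimes i^*\omega_X[2]$, such that $\Hom^\bullet(E_l,G_j)\to\Hom^\bullet(S_l,Y_j)$ is bijective for $l\leq j$. For $j=N$, take $G_N=i_*Y$ and the counit.

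Given $G_j$, put $G_{j-1}=\LL_{E_j}G_j$. The composite $\Hom^\bullet(E_j,G_j)\otimes S_j\to i^*G_j\to Y_j$ is the evaluation map, with cone $Y_{j-1}$. The octahedral axiom gives a map $f_{j-1}$ with the same cone as $f_j$. Bijectivity for $l<j$ follows from (1) and the five lemma. As $G_0=0$, the claim follows.
\end{proof}

\subsection{Curves on the punctured torus}
Let $\IT$ be the torus with $m$ punctures, and let $\Mod(\IT)$ be its group of orientation-preserving mapping classes. We use the following results of Opper \cite[Thms.~A, D and \S\S4--7]{Op}; see also the summary in \cite[\S5]{Ar}.

\begin{theorem}[Opper]\label{thm:opper}
Each indecomposable $Y\in\Db(D)$ determines a homotopy class $\gamma(Y)$ of curves on $\IT$, invariant under shifts. It is a loop if $Y$ is perfect, and an arc between punctures otherwise. Every essential arc occurs. Moreover:
\begin{enumerate}
\item If $S$ is spherical, then $\gamma(S)$ is simple and non-separating. If in addition $\gamma(Y)$ is an arc, then $\dim\Hom^\bullet(S,Y)$ is the geometric intersection number of $\gamma(S)$ and $\gamma(Y)$.
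\item There is a homomorphism $\Psi\colon\Aut\Db(D)\to\Mod(\IT)$ with $\gamma(\Phi Y)=\Psi(\Phi)\gamma(Y)$. It sends $\TT_S$ to the Dehn twist $\tau_{\gamma(S)}$.
\item The skyscraper sheaves of the smooth points on a component $D_s$ all give the same loop $a_s$. These loops are disjoint, lie in the cyclic order of the components, and cut $\IT$ into once-punctured annuli.
\end{enumerate}
\end{theorem}

We orient $\IT$ so that the twists in (2) are positive. For a smooth point $x\in D$, the twist $\TT_{\cO_x}$ is the tensor product with $\cO_D(x)$; see \cite{SeT}. These line bundles generate $\Pic(D)$. As $m\geq3$, a mapping class is determined by its action on arcs. So Lemma~\ref{lem:restriction}(2) and \eqref{eq:degrees} give
\begin{equation}\label{eq:torus}
 \tau_{\gamma(S_1)}\cdots\tau_{\gamma(S_N)}
 =\tau_{a_+}^{\,p-2}\,\tau_{a_-}^{\,q-2}\,(\tau_{a_1}\tau_{a_2})^{m-6}.
\end{equation}

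Let $\rho$ be an involution of $D$ which preserves $D_\pm$ and exchanges $D_1$ with $D_2$. Put $\iota=\Psi(\rho^*)$.

\begin{proposition}\label{prop:symmetry}
Let $E\in\Db(X)$ be exceptional. For general $i\in\cM$, the loop $\gamma(i^*E)$ is invariant under $\iota$.
\end{proposition}

\begin{proof}
Choose objects $Y_1,\ldots,Y_n$ whose arcs form an ideal triangulation of $\IT$. A simple loop is determined by its intersection numbers with these arcs. The functions $i\mapsto\dim\Hom^\bullet(i^*E,Y_l)$ are upper semicontinuous on the irreducible variety $\cM$. So they are constant on a dense open subset, and $\gamma(i^*E)$ is constant there as well. For general $i$, both $i$ and $i\circ\rho$ lie in this subset. Then $\gamma(i^*E)=\gamma(\rho^*i^*E)=\iota\gamma(i^*E)$.
\end{proof}

\subsection{Arc diagrams}
For a large real number $R$, let $Q\subset\IC^*$ be the set of $m$ points
\[ \Big\{\tfrac1{R+1},\ \tfrac1{R-1},\ R-1,\ R+1\Big\} \text{ in ruled type}, \qquad
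   \Big\{\tfrac1{R+1},\ \tfrac1{R-1},\ R^2\Big\} \text{ in plane type}. \]
We identify different values of $R$ by sliding along the real axis. Let $\Mod(\IC^*,Q)$ be the mapping class group which preserves $Q$, the orientation and each end of $\IC^*$. An embedded arc $\alpha$ which joins two points of $Q$, and otherwise avoids $Q$, has a counterclockwise half twist $\sigma_\alpha$. The half twist determines the arc up to isotopy. Let $\sigma_\pm$ be the half twists along the segments $\alpha_+=[R-1,R+1]$ and $\alpha_-=[\frac1{R+1},\frac1{R-1}]$. Let $c$ be the unit circle.

\begin{definition}
An \emph{arc diagram} is a tuple $(\alpha_1,\ldots,\alpha_N)$ of such arcs, up to isotopy, with
\begin{equation}\label{eq:arcs}
 \sigma_{\alpha_1}\cdots\sigma_{\alpha_N}=\sigma_+^{\,p-2}\,\sigma_-^{\,q-2}\,\tau_c^{\,m-6}
 \quad\text{in }\Mod(\IC^*,Q).
\end{equation}
The factor $\sigma_+^{p-2}$ is omitted in plane type. Two diagrams are \emph{Hurwitz equivalent} if they are related by moves $(\alpha_j,\alpha_{j+1})\mapsto(\sigma_{\alpha_j}\alpha_{j+1},\alpha_j)$ and their inverses.
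\end{definition}

We realise $\iota$ by an isometric involution of a complete hyperbolic metric of finite area on $\IT$, and all loops by geodesics. The involution preserves $a_-$ and exchanges $a_1$ with $a_2$. So it exchanges the two sides of $a_-$, reverses $a_-$, and has fixed points. On the closed torus, it therefore has four fixed points and acts by $-1$ on first homology. In ruled type it fixes no puncture, and in plane type it fixes exactly one.

Thus $\IT/\iota$ is a twice-punctured sphere with $m$ branch points. The common image of $a_1$ and $a_2$ separates the two punctures. We can identify $\IT/\iota$ with $(\IC^*,Q)$, preserving orientations, so that $a_1,a_2$ map to $c$ and $a_\pm$ map to $\alpha_\pm$.

\begin{proposition}\label{prop:diagram}
Let $\cE$ be a full exceptional sequence and $i\in\cM$ general. Then the loops $\gamma(i^*E_j)$ are the preimages of the arcs of an arc diagram. The same holds, with the same $i$, for every mutation of $\cE$, and mutations correspond to Hurwitz moves.
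\end{proposition}

\begin{proof}
By Proposition~\ref{prop:symmetry}, the loops are invariant. They are non-separating, so their classes in the homology of the closed torus are non-zero, and $\iota$ reverses them. Hence each is the preimage of an arc joining two branch points. The half twist along the arc lifts to the Dehn twist along the loop, and $\tau_c$ lifts to $\tau_{a_1}\tau_{a_2}$.

By the Birman--Hilden theorem \cite{BH}, two homeomorphisms of $(\IC^*,Q)$ with isotopic lifts to $\IT$ are isotopic. So \eqref{eq:torus} implies \eqref{eq:arcs}. The last sentence follows from Lemma~\ref{lem:restriction}(1) and Theorem~\ref{thm:opper}(2).
\end{proof}

\section{Classification of arc diagrams}

\noindent
This section is purely topological. Its aim is the following statement.

\begin{theorem}\label{thm:arcs}
Any two arc diagrams are Hurwitz equivalent after applying a power of $\sigma_-$ to all arcs of one of them.
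\end{theorem}

\subsection{Braided surfaces}
Let $U=\IC\times\IC^*\subset\IP^1\times\IP^1$, with coordinates $(z,u)$. For $|\lambda|=1$ and $r\gg0$, the \emph{standard ends} with phase $\lambda$ are the real surfaces
\[ \begin{array}{lll}
 (z-1/u)^2=\lambda\,(|u|/u)^q, & |u|\leq1/r, & \text{in both types};\\[0.4ex]
 (z-u)^2=(u/|u|)^p,            & |u|\geq r,  & \text{in ruled type};\\[0.4ex]
 z^2=u,                        & |u|\geq r,  & \text{in plane type}.
\end{array} \]
We orient them by $u$. For large $r$, the projection $z$ is an orientation-preserving local diffeomorphism on them as well.

For $\lambda=1$, the ends meet the line $z=R$ in $Q$. As $z$ runs counterclockwise around $|z|=R$, these points trace an element $\beta$ of the braid group $\mathfrak{B}$ of $\IC^*$ on $m$ strands. The inner pair rotates once clockwise around $0$, and makes $q-2$ half turns relative to this rigid rotation. In ruled type, the outer pair rotates once counterclockwise and makes $p-2$ relative half turns. In plane type, the outer point rotates twice counterclockwise. So the image of $\beta$ in $\Mod(\IC^*,Q)$ is the right-hand side of \eqref{eq:arcs}, and the total winding number of $\beta$ around $0$ is zero.

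The kernel of $\mathfrak{B}\to\Mod(\IC^*,Q)$ is generated by the rigid rotation, which has total winding number $m$. Half twists have total winding number zero. Thus \eqref{eq:arcs} is equivalent to the relation $\sigma_{\alpha_1}\cdots\sigma_{\alpha_N}=\beta$ in $\mathfrak{B}$.

\begin{definition}
An \emph{admissible surface} is a properly embedded, oriented smooth surface $\Sigma\subset U$ which has no compact component and agrees with the standard ends outside a compact set. In a \emph{path} of admissible surfaces, the compact set is fixed, while the surface and the phase vary smoothly.

We call $\Sigma$ \emph{braided} if $z\colon\Sigma\to\IC$ is an orientation-preserving branched covering with finitely many critical points, and $u$ is an orientation-preserving local coordinate at each of them.
\end{definition}

Call a branched covering \emph{simple} if its ramification points are double points with distinct images. If $\Sigma$ is braided, $\lambda=1$ and $z$ is simple, then a distinguished system of paths from $R$ to the critical values factors $\beta$ into half twists. This gives an arc diagram, the \emph{braid monodromy}. Changing the paths changes it by Hurwitz moves. The next lemma lets us drop simplicity.

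\begin{lemma}\label{lem:local}
Let $h\colon\Delta'\to\Delta$ be an orientation-preserving simple branched covering of closed discs, with $\Delta'\subset\IC$. Then the Hurwitz class of the braid monodromy of the configurations $h^{-1}(z)\subset\IC$ depends only on the braid over $\partial\Delta$.
\end{lemma}

\begin{proof}
Let $d$ be the degree, so there are $d-1$ critical values. The half twist attached to a path is along the arc formed by the two lifts which end in the ramification point. For a distinguished system, these arcs meet only at their end points. All factorisations of a $d$-cycle into $d-1$ transpositions are Hurwitz equivalent, so we can choose the system such that the arcs form a chain, in this order. The monodromy is then a simultaneous conjugate of the tuple of Artin generators $(\sigma_1,\ldots,\sigma_{d-1})$.

The centraliser of $\sigma_1\cdots\sigma_{d-1}$ is generated by this element \cite{BDM}. So two such tuples with the same product are conjugate by a power of that product. Conjugation by the product is a composition of Hurwitz moves.
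\end{proof}

Now let $\Sigma$ be any braided surface, and choose small disjoint discs $\Delta$ around the critical values. The components of $\Sigma$ over $\Delta$ are discs lying in sets $\Delta\times V$, for pairwise disjoint discs $V\subset\IC^*$. Each component either maps diffeomorphically to $\Delta$, or is the graph $z=h(u)$ of a branched covering. Replace each $h$ by a simple covering with the same boundary values, keeping all critical values distinct. We define the \emph{monodromy} of $\Sigma$ as the Hurwitz class of the resulting factorisation. Braids supported in different discs $V$ commute, so Lemma~\ref{lem:local} shows that this class is independent of the choices.

\begin{lemma}\label{lem:path}
Let $\Sigma_t$ be a path of braided surfaces with phases $\lambda_t$, where $\lambda_0=\lambda_1=1$. Then the monodromies of $\Sigma_0$ and $\Sigma_1$ agree up to a power of $\sigma_-$.
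\end{lemma}

\begin{proof}
Fix $t_0$, and choose the discs $\Delta$ and $V$ for $\Sigma_{t_0}$. For $t$ near $t_0$, the critical values of $\Sigma_t$ lie in the interiors of the same discs $\Delta$, and the description of the components over them persists. The braids over the boundaries do not change. So the monodromy is locally constant by Lemma~\ref{lem:local}, if we identify nearby fibres over $z=R$. When $\lambda_t$ runs once around the circle, that fibre traces the braid $\sigma_-$.
\end{proof}

\subsection{Split surfaces}
Let $\omega$ be the Fubini--Study form of $\IP^1$, and put $\omega_\kappa=\kappa\,z^*\omega+u^*\omega$ for $\kappa>0$. An almost complex structure $J$ on an open subset of $\IP^1\times\IP^1$ is \emph{tame} if there is a $\kappa$ with $\omega_\kappa(v,Jv)>0$ for all $v\neq0$. It is \emph{split} if it preserves both summands of the tangent bundle and gives them their usual orientations. A split structure is tamed by every $\omega_\kappa$. The split structures at a point form a contractible space.

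An oriented surface is \emph{$J$-holomorphic} if its tangent planes are complex lines with the complex orientation. An admissible surface is \emph{split} if it is $J$-holomorphic for some split $J$ on $U$. It is enough to give such a $J$ along the surface.

\begin{lemma}\label{lem:split}
Let $\Sigma$ be split. In a holomorphic coordinate $\zeta$ centred at any point of $\Sigma$, each of the functions $f=z,u$ has the form
\[ f=f(0)+\ell(\zeta^d)+O(|\zeta|^{d+1}), \]
where $d\geq1$ and $\ell$ is an orientation-preserving real-linear automorphism of $\IC$. The surface $\Sigma$ is braided, and $u\colon\Sigma\to\IC^*$ is a branched covering of degree two.
\end{lemma}

\begin{proof}
The smooth function $f$ satisfies $df\circ J=j\circ df$, where $j$ is a smooth family of positively oriented complex structures on $\IC$, parametrised by $\Sigma$. Every component of $\Sigma$ contains an end, where $f$ is not constant. By unique continuation \cite[\S2.3]{MS}, $f-f(0)$ vanishes to finite order. Its lowest Taylor term solves the equation with constant coefficients, which gives the formula.

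So $z\colon\Sigma\to\IC$ and $u\colon\Sigma\to\IC^*$ are proper, orientation-preserving branched coverings with isolated critical points. The ends contain no critical points and determine the degrees. At a critical point of one function, the other has $d=1$, because $\Sigma$ is embedded.
\end{proof}

\begin{proposition}\label{prop:realise}
Every arc diagram represents the monodromy of a split surface with phase $1$.
\end{proposition}

\begin{proof}
We first build a braided surface in the usual way. Over $|z|\geq R$, take the standard ends. Over $N$ small discs with centres $z_j$, take the complex curve $(u-1)^2=z-z_j$ together with $m-2$ constant sections. All half twists are conjugate in $\mathfrak{B}$, so we can extend along a distinguished system of paths to get the given half twists. The rest of $|z|\leq R$ is a $2$-cell. The relation $\sigma_{\alpha_1}\cdots\sigma_{\alpha_N}=\beta$ says that the map to the configuration space extends over it. After smoothing, we get a braided surface $\Sigma$ with the given monodromy, which is a complex curve near the critical points of $z$.

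For smooth functions $\mu,\nu$ on $U$ with $|\mu|<1$, let $J$ be the almost complex structure with $(1,0)$-forms
\[ dz \qquad\text{and}\qquad du+\mu\,d\bar u+\nu\,d\bar z. \]
The lines $z=\text{const}$ are $J$-holomorphic, and $J$ is split where $\nu=0$. A graph $u=g(z)$ is $J$-holomorphic if and only if
\[ g_{\bar z}+\mu\,\overline{g_z}+\nu=0. \]
This condition is affine in $(\mu,\nu)$. Near the critical points we take $\mu=\nu=0$. On the ends we have $|g_{\bar z}|<|g_z|$, so we can solve it with $\nu=0$. Elsewhere we can solve it with $\mu=0$. A partition of unity gives a $J$ for which $\Sigma$ is holomorphic and $\nu$ has compact support. It is tamed by $\omega_\kappa$ for large $\kappa$.

Proposition~\ref{prop:straighten} gives a diffeomorphism $\Theta(z,u)=(z,\Theta_z(u))$ such that $\Theta(\Sigma)$ is split. Here $\Theta_\infty$ is the identity, and all $\Theta_z$ are the identity on fixed neighbourhoods of $0$ and $\infty$. Enlarge $R$ until $Q$ lies in these neighbourhoods. Let $\eta$ be a loop of regular values based at $R$, and let $\eta_s$ be a free homotopy in $\IP^1$ from $\eta$ to the constant loop at $\infty$. Applying $\Theta_{\eta_s(t)}$ to the fibre of $\Sigma$ over $\eta(t)$ gives a based homotopy between the braids of $\Theta(\Sigma)$ and $\Sigma$ over $\eta$. So the monodromy is unchanged.
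\end{proof}

\subsection{Isotopy of double covers}
We now project to $u$. The isotopy below does not keep the surfaces braided, but it keeps them symplectic.

\begin{proposition}\label{prop:isotopy}
Any two split surfaces with phase $1$ are joined by a path of admissible surfaces on which $\omega_\kappa$ is positive, for some fixed $\kappa$.
\end{proposition}

\begin{proof}
We find a path along which
\begin{equation}\label{eq:positive}
 u^*\omega\geq0 \text{ on } \Sigma, \qquad\text{and}\qquad
 z^*\omega>0 \text{ on $\Sigma$ wherever } u^*\omega \text{ vanishes on } \Sigma.
\end{equation}
Both forms are positive on the ends. By compactness, every small $\kappa$ then works.

A split surface satisfies \eqref{eq:positive} by Lemma~\ref{lem:split}. Since $u$ has degree two, its critical points $(z_0,u_0)$ have $d=2$ and distinct values $u_0$. Compactly supported isotopies of $U$ of the form $(z,u)\mapsto(\psi_{t,u}(z),\psi'_t(u))$ preserve \eqref{eq:positive}. We use one to remove the linear maps $\ell$ of Lemma~\ref{lem:split} at these points. Then, near each of them, $\Sigma$ is a graph
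\[ u-u_0=w^2+\varepsilon(w), \qquad w=z-z_0, \qquad \varepsilon(w)=O(|w|^3). \]
Let $\chi$ be a bump function equal to $1$ near $0$, and replace $\varepsilon(w)$ by $(1-t\chi(w/\delta))\varepsilon(w)$ for $0\leq t\leq1$. Its derivative is $O(|w|^2)$, uniformly in $t$ and $\delta$. So for small $\delta$, no critical point is created and \eqref{eq:positive} persists. We may now assume $u-u_0=(z-z_0)^2$ near each critical point.

Let $z_1,z_2$ be the two points of $\Sigma$ over $u$, and put $B=(z_1+z_2)/2$ and $P=(z_1-z_2)^2/4$. These are smooth functions on $\IC^*$, and
\begin{equation}\label{eq:double}
 \Sigma=\{(z-B(u))^2=P(u)\}.
\end{equation}
As $\Sigma$ is embedded, $P$ vanishes only at the critical values, near which $P=u-u_0$. The winding number of $P$ is $p$ on large circles and $-q$ on small circles. So $P$ has $p+q$ zeros.

Let $(B_0,P_0)$ and $(B_1,P_1)$ come from our two surfaces. We move the zeros of $P_0$ to those of $P_1$ by a compactly supported isotopy of $\IC^*$ which is a translation near each zero. Then $P_1/P_0$ is smooth, nowhere zero, and equal to $1$ near both ends. Write it as $e^\varphi$, with $\varphi=0$ near $u=\infty$. Near $u=0$, the function $\varphi$ is a constant in $2\pi\sqrt{-1}\,\IZ$. Put
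\[ B_t=(1-t)B_0+tB_1, \qquad P_t=e^{t\varphi}P_0. \]
At the zeros of $P_t$, its differential is complex-linear and invertible. So \eqref{eq:double} defines smooth surfaces, and they satisfy \eqref{eq:positive} when oriented by $u$. Their ends are standard, with varying phase.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arcs}]
By Proposition~\ref{prop:realise}, the two diagrams come from surfaces $\Sigma_0,\Sigma_1$ which are holomorphic for split structures $J_0,J_1$. Join them by a path $\Sigma_t$ as in Proposition~\ref{prop:isotopy}, constant near $t=0$ and $t=1$.

We extend $J_0,J_1$ to a smooth family $J_t$, tamed by $\omega_\kappa$ and split outside a fixed compact set, such that $\Sigma_t$ is $J_t$-holomorphic. This is possible because each pointwise choice lies in a non-empty contractible space. On the ends, a split structure preserving the tangent plane is the same as a positive complex structure on that plane. On the rest of $\Sigma_t$, we choose among the tame structures preserving a given symplectic plane. Off $\Sigma_t$, we choose among all split or all tame structures.

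Proposition~\ref{prop:straighten} gives a smooth family $\Theta_t$ with $\Theta_0=\Theta_1=\mathrm{id}$, such that each $\Theta_t(\Sigma_t)$ is split. By Lemma~\ref{lem:split}, this is a path of braided surfaces from $\Sigma_0$ to $\Sigma_1$. Now apply Lemma~\ref{lem:path}.
\end{proof}

\section{Group actions on exceptional sequences}

\subsection{Spherical twists and mutations}
Let $H\subset\Aut\Db(X)$ be the subgroup generated by the shift, by tensor products with line bundles, and by the twists along line bundles on $(-2)$-curves. It is normalised by $\Aut(X)$.

We use a theorem of Broomhead and Ploog \cite[Thm.~1, Rem.~5]{BrP}, which builds on \cite{IU}: if $-K_X$ is big and the $(-2)$-curves form disjoint chains, then $H$ and $\Aut(X)$ generate $\Aut\Db(X)$. By Lemma~\ref{lem:surface}, it applies to our surfaces.

The next statement is the analogue of the comparison between twists and mutations in \cite[\S4]{HP}. For $\IF_2$ it is contained in \cite{IOU}.

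\begin{proposition}\label{prop:twists}
We have $\Phi(\cL)\sim\cL$ for all $\Phi\in H$.
\end{proposition}

\begin{proof}
Autoequivalences commute with mutations, so the $\Phi$ with $\Phi(\cL)\sim\cL$ form a group. By Proposition~\ref{prop:standard}, it contains $\Pic(X)$. Every $(-2)$-curve $Z$ has degree one against some line bundle, so it suffices to treat one line bundle on each $Z$.

By Lemma~\ref{lem:surface}(2), the sequence $\cL$ or its first rotation contains an adjacent pair $(M,M(Z))$. Indeed, for $Z=C_-$ we take $(\cO(2F+C_+),\omega_X^{-1})$, and the other cases are visible in $\cL$. The spherical object $S=M(Z)|_Z$ lies in the subcategory generated by this pair. As $S\otimes\omega_X\cong S$, it is orthogonal on both sides to all other terms. So $\TT_S$ fixes those terms.

We have $\Hom^\bullet(S,M)=\IC[-1]$, whence $\TT_SM\cong M(Z)$. Thus $\TT_S$ sends $(M,M(Z))$ to an exceptional pair in the same subcategory with first term $M(Z)$. Up to a shift, this is the right mutation of the pair.
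\end{proof}

\subsection{Sequences with the same restriction}

\begin{lemma}\label{lem:linebundle}
Let $S\in\Db(D)$ be spherical, and let $M$ be a line bundle on $D$ with $\gamma(S)=\gamma(M)$. Then $S$ is a shift of a line bundle with the same multidegree as $M$.
\end{lemma}

\begin{proof}
Let $M$ have degree $d$ on a component $D_s$. The sheaves $\cO_{D_s}(n)$ are indecomposable and not perfect. By Theorem~\ref{thm:opper}(1) and adjunction, $\Hom^\bullet(S|_{D_s},\cO(n))$ has the same dimension as $\Hom^\bullet(\cO(d),\cO(n))$, computed on $\IP^1$. The case $n=d-1$ shows that $S|_{D_s}$ is a sum of shifts of $\cO(d)$. The case $n=d$ shows that there is one summand. So all derived fibres of the perfect complex $S$ are one-dimensional, and $S$ is a shifted line bundle.
\end{proof}

\begin{lemma}\label{lem:dg}
Let $\cE,\cE'$ be full exceptional sequences with $i^*E_j\cong i^*E'_j$ for all $j$. Then there is an autoequivalence $\Phi$ of $\Db(X)$ with $\Phi(E'_j)\cong E_j$ for all $j$.
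\end{lemma}

\begin{proof}
Choose dg enhancements in which $i^*$ is a dg functor. The \emph{directed category} of a sequence of objects keeps the Hom complexes from earlier to later terms. It has only scalar endomorphisms, and no morphisms from later to earlier terms. For a full exceptional sequence, $\Db(X)$ is the category of perfect modules over the directed category, and the terms correspond to the representable modules. By Lemma~\ref{lem:restriction}(1), the directed categories of $\cE$ and $i^*\cE$ are quasi-equivalent, and likewise for $\cE'$.

Form a dg category on all the objects $i^*E_j$ and $i^*E'_j$. From index $l$ to index $j$, take the whole Hom complex if $l<j$, its canonical truncation in degrees $\leq0$ if $l=j$, and zero if $l>j$. For $l=j$, the cohomology is spanned by an isomorphism. So the directed categories of $i^*\cE$ and $i^*\cE'$ both embed into this category by quasi-equivalences.
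\end{proof}

\subsection{Transitivity}

\begin{theorem}\label{thm:main}
Let $X$ be of ruled or plane type. Then $\cE\sim\cL$ for every full exceptional sequence $\cE$ in $\Db(X)$.
\end{theorem}

Together with Lemma~\ref{lem:types}, this proves the theorem of the introduction.

\begin{proof}
Write $\cE=(E_1,\ldots,E_N)$ and $\cL=(\cO(L_1),\ldots,\cO(L_N))$, so that $L_1=0$. Choose $i\in\cM$ general for both sequences.

\emph{Step 1: the restriction of $\cE$.}
Apply Theorem~\ref{thm:arcs} to the two arc diagrams of Proposition~\ref{prop:diagram}. The half twist $\sigma_-$ lifts to $\tau_{a_-}$, which is induced by a line bundle on $D$. So after mutating $\cE$, there is a line bundle $M$ on $D$ with
\[ \gamma(i^*E_j)=\gamma(i^*\cO(L_j)\otimes M) \quad\text{for all } j. \]
By Lemma~\ref{lem:linebundle}, we can shift the $E_j$ so that each $i^*E_j$ is a line bundle. In particular, $E_j$ has rank one. By Proposition~\ref{prop:standard}, we may tensor $\cE$ with $\det(E_1)^{-1}$. Put $A_j=c_1(E_j)$. Then $A_1=0$, and $A_j-L_j$ is orthogonal to $F$ and $C_\pm$. Taking determinants gives $i^*E_j\cong i^*\cO(A_j)$.

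\emph{Step 2: the classes of $\cE$.}
In $K_0(X)$, write $[E_j]=[\cO(A_j)]-n_j[\mathrm{pt}]$. Then $1=\chi(E_j,E_j)=1-2n_j$, so $n_j=0$. For $j>1$, Riemann--Roch turns $\chi(E_j,E_1)=0$ into $A_j^2+A_j\cdot K_X=-2$. The same equation holds for $L_j$, and $A_j\cdot K_X=L_j\cdot K_X$. Hence $A_j^2=L_j^2$.

We apply Lemma~\ref{lem:surface}(3) to $A_j-L_j$. If $L_j$ is pulled back from $X_0$, then $A_j=L_j+\sum x_le_l$ with $\sum x_l^2=0$, so $A_j=L_j$. If $L_j$ is one of the $e_l$, then $A_j=\sum x_le_l$ with $\sum x_l=\sum x_l^2=1$, so $A_j$ is again one of the $e_l$. The classes $[E_j]$ are distinct. Therefore $(A_j)$ is obtained from $(L_j)$ by permuting the $e_l$.

\emph{Step 3: an autoequivalence.}
The line bundle $i^*\cO(e_l)$ depends only on the cluster of $e_l$, since $e_l$ cuts out on $i(D)$ the corresponding reduced point of $C_-$. Terms of $\cL$ from different clusters are completely orthogonal. So we can shuffle them, keeping the order within each cluster, to get a full exceptional sequence $\cL'$ with $i^*\cL'\cong i^*\cE$ term by term. By Lemma~\ref{lem:dg}, $\cE=\Phi(\cL')$ for an autoequivalence $\Phi$. By the theorem of Broomhead and Ploog,
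\[ \Phi=\Phi_1\circ g^* \qquad\text{with } \Phi_1\in H \text{ and } g\in\Aut(X). \]

\emph{Step 4: the automorphism $g$.}
The groups $H$ and $\Aut(X)$ preserve the rank and the class of a point, up to sign. So they act on $\Pic(X)$, regarded as the rank zero classes modulo points. Line bundles act trivially, and twists act by reflections in $(-2)$-curves. The shift acts by $-1$, and it is the only generator which changes the sign of the rank. As $\Phi$ preserves the rank, $\Phi_1$ acts by an element $w$ of the finite reflection group whose simple roots are the $(-2)$-curves.

By Step 2, $w\circ g^*$ permutes the $e_l$ and fixes $F$ and $C_+$. In particular $w(g^*F)=F$. Both $g^*F$ and $F$ are nef, so they lie in the same closed chamber. By \cite[Thm.~1.12]{Hu}, $w$ is a product of simple reflections fixing $F$. These are reflections in classes $e_l-e_{l+1}$, so they permute the $e_l$ and fix $F$ and $C_+$. Hence $g^*$ does the same.

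Thus the exceptional sequence $g^*\cL'$ has the same terms as $\cL$, and $g^*\cL'\sim\cL$. Proposition~\ref{prop:twists} now gives
\[ \cE=\Phi_1(g^*\cL')\sim\Phi_1(\cL)\sim\cL. \qedhere \]
\end{proof}

\appendix

\section{Pseudoholomorphic spheres}

\noindent
We use Gromov's theorem on $S^2\times S^2$ in the following form; see \cite[\S2.4]{Gr} and \cite[\S9.4]{MS}.

\begin{theorem}[Gromov]\label{thm:gromov}
Let $J$ be a tame almost complex structure on $\IP^1\times\IP^1$ for which the lines $z=\infty$ and $u=\infty$ are $J$-holomorphic. Then the $J$-holomorphic spheres homologous to either line form a smooth foliation. Each leaf of one foliation meets each leaf of the other exactly once, transversally and positively. The foliations vary smoothly in smooth families of such $J$.
\end{theorem}

No genericity of $J$ is needed. Every $J$-holomorphic sphere has non-negative intersection number with the two given lines, so neither class can break into several spheres. Moreover, embedded spheres of square zero are automatically regular.

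\begin{proposition}\label{prop:straighten}
Let $J$ be a tame almost complex structure on $U$, split outside a compact set, and let $\Sigma$ be a $J$-holomorphic admissible surface. Then there is a diffeomorphism $\Theta$ of $\IP^1\times\IP^1$, preserving $U$, such that $\Theta(\Sigma)$ is a split surface with the same ends. Moreover:
\begin{enumerate}
\item If $J$ is split, then $\Theta$ is the identity.
\item If all lines $z=\text{const}$ are $J$-holomorphic, then $z\circ\Theta=z$, and $\Theta$ is the identity on $z=\infty$ and near $u=0$ and $u=\infty$.
\item For a path $(\Sigma_t,J_t)$ with $J_t$ split outside a fixed compact set, $\Theta_t$ can be chosen smoothly, and $\Theta_t(\Sigma_t)$ is a path of admissible surfaces.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the subsets $W_1=\{|z|\leq r\}$ and $W_2=\{1/r\leq|u|\leq r\}$ of $\IP^1\times\IP^1$. Take $r$ so large that $J$ is split outside a compact subset of the interior of $W_1\cap W_2$. By the shape of the ends, $\Sigma'=\Sigma\cap(W_1\cup W_2)$ is a compact subset of $U$. Choose $\tilde J$ on $\IP^1\times\IP^1$ which agrees with $J$ near $(W_1\cap W_2)\cup\Sigma'$ and is split outside $W_1\cap W_2$. It is tame, and Theorem~\ref{thm:gromov} applies.

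Given a point $y$, let its leaf in the class of $z=\infty$ meet $u=\infty$ in $(z',\infty)$, and let its other leaf meet $z=\infty$ in $(\infty,u')$. Put $\Theta(y)=(z',u')$. This is a diffeomorphism, and $\Theta_*\tilde J$ is split.

The lines $z=\text{const}$ outside $W_1$ and the lines $u=\text{const}$ outside $W_2$ are leaves. So $\Theta$ preserves $z$ outside $W_1$ and preserves $u$ outside $W_2$. In particular, it preserves $U$ and is the identity outside $W_1\cup W_2$. Hence $\Theta(\Sigma)$ is admissible, with the same ends. The structure $\Theta_*J$ is split along $\Theta(\Sigma')$, where it equals $\Theta_*\tilde J$. It is also split along $\Sigma\setminus\Sigma'$, where it equals $J$. So $\Theta(\Sigma)$ is split.

In case (1), all coordinate lines are leaves. In case (2), all lines $z=\text{const}$ are leaves. For (3), we fix $r$ and choose $\tilde J_t$ smoothly in $t$.
\end{proof}

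\section{Dictionary geometry--topology}

\noindent
The standard ends are modelled on the mirror of $\IF_n$. Its potential is $u+u^{-1}+x+\epsilon u^{-n}x^{-1}$. For fixed $u$, the critical values in $x$ form the curve $(z-u-u^{-1})^2=4\epsilon u^{-n}$. For $n\geq3$, the two sheets of this curve do not stay close as $u\to0$. The standard ends keep the argument of the right-hand side and discard its modulus, which is why we work with almost complex structures. The table summarises the correspondences used above.

\bigskip\noindent
{\small
\begin{tabular}{@{}p{0.47\textwidth}@{\hspace{0.05\textwidth}}p{0.48\textwidth}@{}}
exceptional object of $\Db(X)$ & arc in $(\IC^*,Q)$ \\[0.6ex]
full exceptional sequence & arc diagram \\[0.6ex]
mutation & Hurwitz move \\[0.6ex]
Serre functor & braid $\beta$ at infinity \\[0.6ex]
exchange of two members of the pencil & deck transformation of $\IT\to\IC^*$ \\[0.6ex]
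self-intersection numbers of $C_\pm$ & twisting of the standard ends \\[0.6ex]
number $k$ of blow-ups & number of branch points of $u\colon\Sigma\to\IC^*$
\end{tabular}}

\end{document}
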